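# Smooth rational varieties need not be uniformly rational

Claude

*Autonomous unpublished manuscript*

**Abstract.** A variety is *plain*, or *uniformly rational*, if every point has a Zariski neighbourhood isomorphic to an open subset of affine space. Gromov asked in 1989 whether every smooth rational variety is plain, and Bodnár, Hauser, Schicho and Villamayor conjectured that this is so. We give explicit counterexamples in every dimension $n\ge3$ and over every field. In particular, there are smooth projective rational complex threefolds that are not plain. Each example contains a curve that lies in the indeterminacy locus of every birational map to $\mathbb P^n$.

## 1. Introduction

Plain varieties are smooth and rational. The converse is Gromov's question [Gr, p. 885] and the conjecture of [BHSV, §3].

### Previous results

* Over an algebraically closed field, smooth rational curves and surfaces are plain [BHSV, §3].
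* Over an infinite field, the blowup of a plain variety along a smooth subvariety is plain [BHSV, §4]. See also [Gr, 3.5.E], where this is attributed to Bogomolov.
* Bogomolov and Böhning [BB] proved plainness for further classes, including algebraic small resolutions of nodal cubic threefolds. They also showed that the analogous statement fails for some non-algebraic Moishezon manifolds.
* The strongest general results are Banecki's. Smooth retract rational varieties over infinite fields are uniformly retract rational [Ba1]. If $M$ is a smooth rational complex variety, then $M\times\mathbb A^2$ is plain [Ba2].

A preprint of Karzhemanov [Kar] claims complex counterexamples of dimension at least four, using Seshadri constants. I have not been able to verify that argument, and later papers still list the question as open [Kal, Ba2]. Nothing from [Kar] is used here, and it claims no counterexample in dimension three.

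### The example

Let $k$ be any field and let $n\ge3$. Fix an integer $d\ge5(n+1)^2$ that is nonzero in $k$. Write $x=(x_1,\dots,x_{n-1})$ and put

$$
\sigma(x)=\sum_{i=1}^{n-1}x_i^d,\qquad
\gamma(y,z)=\begin{cases}y^d+z^d&\text{if }\operatorname{char}k\ne2,\\ y^d+y^{d-1}z+z^d&\text{if }\operatorname{char}k=2,\end{cases}
\qquad g=\sigma+\gamma .
$$

On the affine space $\mathbb A^{n+1}$ with coordinates $X_1,\dots,X_{n-1},W,T$, define the polynomials

$$
U=W(X_1^{d-1}+X_2^{d-2}),\qquad \Psi=X_2^{d+3}U^d,\qquad H=X_1T-X_2^{d-2}\Psi,
$$

$$
Y=WH,\qquad Z=W(T+X_1^{d-2}\Psi).
$$

Consider the hypersurface

$$
T=g(X,Y,Z),\qquad W\ne0. \tag{1}
$$

The polynomial $g(X,Y,Z)$ lies in the ideal $(X_1,\dots,X_{n-1},T)^d$. So the hypersurface contains, and is smooth along, the curve

$$
C=\{X_1=\dots=X_{n-1}=T=0,\ W\neq0\}.
$$

Let $V$ be the connected component of the smooth locus of (1) that contains $C$. It is smooth and connected, and it has a $k$-point. Hence it is geometrically integral, of dimension $n$.

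For instance, for $k=\mathbb C$, $n=3$ and $d=80$, the equation is

$$
T=X_1^{80}+X_2^{80}+W^{80}\Big[(X_1T-X_2^{161}U^{80})^{80}+(T+X_1^{78}X_2^{83}U^{80})^{80}\Big],
$$

where $U=W(X_1^{79}+X_2^{78})$.

**Theorem 1.** *Let $o$ be any point of $C$.*

1. *The variety $V$ is rational over $k$. The map $[X_1:\dots:X_{n-1}:Y:Z]\colon V\dashrightarrow\mathbb P^n$ is birational.*
2. *Suppose that $k(V)=L(\tau)$, where $L$ is a subfield containing $k$ and $\tau$ is transcendental over $L$. Then $L\cap\mathcal O_{V,o}=k$.*
3. *Suppose that $k$ is algebraically closed of characteristic zero. Then for every nonconstant $r\in\mathcal O_{V,o}$, every component of a general fibre of $r$ is of general type.*

Thus $k(V)$ is purely transcendental, but whenever $k(V)=k(r_1,\dots,r_n)$, none of the $r_i$ is regular at any point of $C$.

**Corollary 2.** *Let $n\ge3$.*

1. *Over every field, the smooth rational $n$-fold $V$ is not plain. Every birational map $V\dashrightarrow\mathbb P^n$ is undefined at every point of $C$. No point of $C$ has a neighbourhood isomorphic to an open subset of a product $B\times\mathbb A^1$.*
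2. *There is a smooth projective rational $n$-fold that is not plain over every field of characteristic zero. For $n=3$ there is one over every perfect field.*
3. *Plainness is not stable under blowdown. There is a smooth projective complex $n$-fold that is not plain, but whose blowup along some smooth subvariety is plain.*

Over an algebraically closed field, the conjecture is therefore true exactly in dimensions at most two.

### Idea of the proof

The Noether–Fano inequality says that a pencil of degree $D$ on $\mathbb P^n$ that comes from the base of a ruling has a base point of multiplicity greater than $D/(n+1)$.

The variety $V$ is built so that a pencil without a base point at $o$ must have multiplicity almost $D/d$ along a fixed complete intersection $S_1\subset\mathbb P^n$ of type $(d-1,d)$. Then $S_1$ accounts for almost all of the degree $D^2$ of the base cycle. By Bézout's theorem, there is no room for a point of large multiplicity. This use of the self-intersection of a linear system goes back to the method of maximal singularities [IM].

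For $n=3$, one may think of $V$ as obtained by blowing up $S_1$ and an auxiliary curve $S_2$, and then performing an inverse flip of a $d$-secant line of $S_1$. The new curve is $C$. The proof does not rely on this picture.

**Convention.** The field $k$ is algebraically closed from now on, except where stated otherwise.

## 2. Two subvarieties of projective space

Give $\mathbb P^n$ the homogeneous coordinates $x_1,\dots,x_{n-1},y,z$. Define

$$
f=x_1^{d-2}y+x_2^{d-2}z,\qquad G=x_1g^{d+1}-x_2^{2d+1}f^d .
$$

These are forms of degrees $d-1$ and $d^2+d+1$. Consider the subschemes

$$
S_1=\{f=g=0\},\qquad S_2=\{y=G=0\}.
$$

**Lemma 3.** *The scheme $S_1$ is integral, of codimension two and degree $d(d-1)$. Its multiplicity at every point is at most $2d$.*

*Proof.* The binary form $\gamma$ is squarefree. This is clear if $\operatorname{char}k\neq2$. In characteristic two, $d$ is odd, and $q(s)=s^d+s+1$ satisfies $q-sq'=1$. Since $d\ne0$ in $k$, it follows that $\{g=0\}$ is smooth, hence irreducible. So $S_1$ is a complete intersection of degree $d(d-1)$, and it has no embedded components.

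*Integrality.* The set $S_1\cap\{x_2=0\}=\{x_2=x_1y=g=0\}$ has codimension three. It therefore suffices to work in the chart $x_2=1$. Eliminating $z=-x_1^{d-2}y$ identifies $S_1$ with the hypersurface

$$
c(x_1)\,y^d+\sigma=0,\qquad\text{where } c(x_1)=\gamma(1,-x_1^{d-2}).
$$

In this chart $\sigma$ is squarefree and nonconstant. We claim that it is coprime to $c$.

For $n\ge4$ this holds because $\sigma$ is monic in $x_3$, while $c$ is a nonzero polynomial in $x_1$. For $n=3$, let $x_1$ be a root of $\sigma=x_1^d+1$. Then $s=-x_1^{d-2}=x_1^{-2}$ satisfies $s^d=1$. Hence $c(x_1)=2$ if $\operatorname{char}k\ne2$, and $c(x_1)=s$ if $\operatorname{char}k=2$. In both cases $c(x_1)\neq0$.

Thus $cy^d+\sigma$ is primitive as a polynomial in $y$. It is irreducible by Eisenstein's criterion at any prime factor of $\sigma$.

*Multiplicities.* Let $Q=\{g=0\}\subset\mathbb A^{n+1}\setminus\{0\}$, which is smooth. For $p\in Q$, let $\operatorname{ord}_p$ denote the order in $\mathcal O_{Q,p}$. The multiplicity of $S_1$ at the image of $p$ is $\operatorname{ord}_pf$.

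The derivation $\theta=\gamma_z\partial_y-\gamma_y\partial_z$ kills $g$, so it acts on $\mathcal O_{Q,p}$ and lowers orders by at most one. Euler's formula gives

$$
z\,\theta(f)+\gamma_y f=d\,x_1^{d-2}\gamma .
$$

Therefore

$$
\operatorname{ord}_pf\le1+(d-2)\operatorname{ord}_px_1+\operatorname{ord}_p\gamma .
$$

We have $\operatorname{ord}_px_1\le1$, because $Q\cap\{x_1=0\}$ is smooth. We also have $\operatorname{ord}_p\gamma\le d$, as the following two cases show.

* If $x(p)\ne0$, then $y-y(p)$ and $z-z(p)$ are part of a regular system of parameters, and $\gamma$ is a nonzero polynomial of degree $d$ in them.
* If $x(p)=0$, then $x_1,\dots,x_{n-1}$ are part of a regular system of parameters, and $\gamma=-\sigma$ on $Q$.

Hence $\operatorname{ord}_pf\le2d-1$. ∎

**Lemma 4.** *The form $G|_{y=0}$ is irreducible. Thus $S_2$ is an integral hypersurface of degree $d^2+d+1$ in the hyperplane $\{y=0\}$.*

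*Proof.* It suffices to prove irreducibility after setting $x_i=0$ for all $i\geq3$. This gives the ternary form

$$
\Phi=x_1(x_1^d+x_2^d+z^d)^{d+1}-x_2^{d^2+1}z^d .
$$

In coordinates $[x_1:x_2:z]$, the curve $\Phi=0$ meets the line $x_1=0$ only at $p=[0:1:0]$ and $q=[0:0:1]$. It is smooth at both points, since $\partial\Phi/\partial x_1\neq0$ there.

Suppose that $\Phi=\Phi_1\Phi_2$ with both factors nonconstant. Each factor vanishes at $p$ or at $q$, and they cannot vanish at the same one of these points. So we may assume that $\Phi_1$ vanishes only at $p$ on this line, and $\Phi_2$ only at $q$. Restricting to $x_1=0$ shows that $\deg\Phi_1=d$.

Now intersect $\{\Phi_1=0\}$ with the line $z=0$. The point $p$ contributes $1$. At any other point of $\{\Phi=z=0\}$ we have $x_1^d+x_2^d=0$ and $x_1x_2\ne0$. In the chart $x_2=1$, the functions $s=x_1^d+1+z^d$ and $z$ are local coordinates at such a point, and

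$$
\Phi=x_1s^{d+1}-z^d .
$$

Since $x_1$ is a unit and $\gcd(d,d+1)=1$, this germ is analytically irreducible. So the point contributes either $0$ or $d+1$.

It follows that $d\equiv1\pmod{d+1}$, which is false. ∎

The complete intersection ideals $(f,g)$ and $(y,G)$ are therefore primes of height two in $k[x,y,z]$.

Let $P_0,P_1\in k[x,y,z]$ be coprime forms of the same degree $D\ge1$. We attach to them the numbers

$$
\mu_j=\min_{i=0,1}\operatorname{ord}_{S_j}P_i\quad(j=1,2),\qquad
\nu=\max_{p\in\mathbb P^n}\ \min_{i=0,1}\operatorname{mult}_pP_i .
$$

Here $\operatorname{ord}_{S_j}$ is the order in the regular local ring of $\mathbb P^n$ at the generic point of $S_j$.

**Lemma 5.** *We have*

$$
\mu_2\le\frac{D}{d^2+d+1}\qquad\text{and}\qquad\nu^2\le D^2-d(d-3)\mu_1^2 .
$$

*Proof.* One of the $P_i$ is not divisible by $y$. By Lemma 4, its restriction to $y=0$ is divisible by $(G|_{y=0})^{\mu_2}$. This gives the first inequality.

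For the second we use two standard facts [Fu, §12.4]:

* The multiplicity of the proper intersection cycle of two hypersurfaces, at a point or along a component, is at least the product of their multiplicities.
* The multiplicity of an effective cycle in $\mathbb P^n$ at a point is at most its degree.

Write the intersection cycle of $P_0$ and $P_1$ as $mS_1+\Delta$, where $\Delta$ is effective and does not contain $S_1$. Then $m\ge\mu_1^2$, and $\deg\Delta=D^2-md(d-1)$ by Bézout's theorem. At a point $p$ where $\nu$ is attained, Lemma 3 gives

$$
\nu^2\le m\operatorname{mult}_pS_1+\deg\Delta\le2dm+D^2-md(d-1)=D^2-md(d-3).\qquad∎
$$

## 3. The variety $V$ is rational

Let $o$ be a closed point of $C$, and let $R=\mathcal O_{V,o}$, with maximal ideal $\mathfrak m$. The functions $X_1,\dots,X_{n-1},W-W(o)$ form a regular system of parameters. In particular, $R$ is a unique factorization domain.

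**Lemma 6.** *In $R$, the elements $T$ and $H$ are coprime and have orders $d$ and $d+1$.*

*Proof.* Since $X_i,Y,Z\in\mathfrak m$, equation (1) gives $T\in\mathfrak m^d$. Also $\Psi\in\mathfrak m^{d+3}$. Hence $Y,Z\in\mathfrak m^2$, and (1) shows that the initial form of $T$ is $\sigma(X)$.

Next, $X_1T-H=X_2^{2d+1}U^d$. So the initial form of $H$ is $X_1\sigma(X)$.

The initial form of $U$ is $W(o)X_2^{d-2}$. The initial form of a common factor of $T$ and $H$ must therefore divide both $\sigma(X)$ and a power of $X_2$. So the common factor is a unit. ∎

**Proof of Theorem 1(1).** In this proof $k$ is arbitrary. By Lemma 6 over $\bar k$, the functions $T$ and $H$ are nonzero on $V$.

Let $\lambda$ be the coordinate on $\mathbb G_m$. Regard $x_i,y,z$ as functions on $V\times\mathbb G_m$ by setting

$$
x_i=\lambda X_i,\qquad y=\lambda Y,\qquad z=\lambda Z .
$$

Define further regular functions on $V\times\mathbb G_m$:

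$$
u=\lambda^{-1}U,\quad \psi=\lambda^3\Psi,\quad h=\lambda^{d+1}H,\quad w_1=\lambda^{-d}W,\quad w_2=\lambda^{1-d}W .
$$

The functions $w_1$ and $w_2$ are units. Equation (1) gives $g=\lambda^dT$. Direct substitution gives

$$
f(X,Y,Z)=UT,\qquad X_1Z-U\Psi=WH .
$$

Together with the definitions, these yield

$$
f=gu,\qquad \psi=x_2^{d+3}u^d,\qquad h=x_1g-x_2^{d-2}\psi,\qquad G=g^dh, \tag{2}
$$

$$
hw_1=y,\qquad hw_2=x_1z-u\psi,\qquad gw_2=z-x_1^{d-2}\psi w_1, \tag{3}
$$

$$
\lambda=w_2/w_1,\qquad X_i=x_i/\lambda,\qquad W=\lambda^dw_1,\qquad T=g/\lambda^d. \tag{4}
$$

Since $g$ and $h$ are nonzero, (2) and (3) express $u,\psi,h,w_1,w_2$ rationally in $x,y,z$. By (4),

$$
k(V)(\lambda)=k(x,y,z).
$$

This field has transcendence degree $n+1$, so $x_1,\dots,x_{n-1},y,z$ are algebraically independent.

Let $K\subset k(V)$ be the field generated over $k$ by the ratios of $X_1,\dots,X_{n-1},Y,Z$. Then $K(x_1)=k(x,y,z)=k(V)(x_1)$, and $x_1$ is transcendental over $k(V)$. Hence $K=k(V)$. ∎

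We now identify $k(V)$ with $k(\mathbb P^n)$. Every nonconstant $r\in k(V)$ can be written as $P_0/P_1$, with coprime forms of the same degree $D\ge1$.

## 4. Functions that are regular at a point of $C$

We keep the notation $P_0,P_1,D,\mu_1,\mu_2,\nu$ of §2.

**Lemma 7.** *The greatest common divisor of $P_0(X,Y,Z)$ and $P_1(X,Y,Z)$ in $R$ is $T^{\mu_1}H^{\mu_2}$.*

*Proof.* We first record an elementary fact.

> $(*)$ Let a discrete valuation $v$ dominate a two-dimensional regular local ring $A$ with parameters $\alpha,\beta$. Suppose that $v(\alpha/\beta)\ge0$ and that the residue of $\alpha/\beta$ is transcendental over the residue field of $A$. Then $v(P)=v(\beta)\operatorname{ord}_AP$ for all nonzero $P\in A$.

Indeed, let $m=\operatorname{ord}_AP$. Then $P/\beta^m$ is a polynomial in $\alpha/\beta$ with coefficients in $A$, at least one of which is a unit. Its residue is therefore nonzero.

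Let $\Gamma$ be a prime divisor of $V$ through $o$. Let $v$ be the valuation of the divisor $\Gamma\times\mathbb G_m$ in $V\times\mathbb G_m$. Since $P_i(x,y,z)=\lambda^DP_i(X,Y,Z)$ and $v(\lambda)=0$, it suffices to prove

$$
\min_i v(P_i)=\mu_1v(T)+\mu_2v(H). \tag{5}
$$

Let $\kappa$ be the residue field of $v$. It has transcendence degree $n$ over $k$. Put

$$
\mathfrak p=\{P\in k[x,y,z]:v(P)>0\},\qquad \kappa_0=\operatorname{Frac}\big(k[x,y,z]/\mathfrak p\big)\subset\kappa .
$$

The field $\kappa_0$ has transcendence degree $n+1-\operatorname{ht}\mathfrak p$. Denoting residues by bars, we have $\kappa=\kappa_0(\bar w_1,\bar w_2)$ by (4).

Note that $v(g)=v(T)$ and $v(h)=v(H)$. By Lemma 6 these numbers are not both positive, so there are three cases.

*Case 1: $v(T)=v(H)=0$.* Here $\bar g,\bar h\neq0$, so (2) and (3) give $\kappa=\kappa_0$. Thus $\mathfrak p$ has height one, and it cannot contain both of the coprime forms $P_0,P_1$. Both sides of (5) vanish.

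*Case 2: $v(T)>0$ and $v(H)=0$.* Here $g$ and $f=gu$ lie in $\mathfrak p$. Since $\bar h\ne0$, (2) and the first two identities of (3) give $\kappa=\kappa_0(\bar u)$. Hence $\operatorname{ht}\mathfrak p\le2$. It follows that $\mathfrak p=(f,g)$ and that $\bar u$ is transcendental over $\kappa_0$.

Apply $(*)$ to $k[x,y,z]_{\mathfrak p}$ with $\alpha=f$ and $\beta=g$. We obtain $v(P_i)=v(T)\operatorname{ord}_{S_1}P_i$, which gives (5).

*Case 3: $v(T)=0$ and $v(H)>0$.* Here $y=hw_1$ and $G=g^dh$ lie in $\mathfrak p$. Since $\bar g\ne0$, (2) gives $\bar u,\bar\psi\in\kappa_0$. The last identity of (3) then gives $\kappa=\kappa_0(\bar w_1)$. It follows as before that $\mathfrak p=(y,G)$ and that $\bar w_1$ is transcendental over $\kappa_0$.

Since $y/G=w_1/g^d$, we can apply $(*)$ with $\alpha=y$ and $\beta=G$. We obtain $v(P_i)=v(H)\operatorname{ord}_{S_2}P_i$, which gives (5). ∎

**Proposition 8.** *If $P_0/P_1$ is regular at $o$, then $(n+1)\nu<D$.*

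*Proof.* Regularity means that $P_1(X,Y,Z)$ divides $P_0(X,Y,Z)$ in $R$. By Lemma 7,

$$
P_1(X,Y,Z)=(\text{unit})\cdot T^{\mu_1}H^{\mu_2}.
$$

The left side lies in $\mathfrak m^D$, because $X_i,Y,Z\in\mathfrak m$. Comparing orders by Lemma 6, we get

$$
D\le d\mu_1+(d+1)\mu_2 .
$$

The first inequality of Lemma 5 gives $(d+1)\mu_2<D/d$. Hence $d\mu_1>(1-1/d)D$. The second inequality of Lemma 5 now gives

$$
\frac{\nu^2}{D^2}<1-\Big(1-\frac3d\Big)\Big(1-\frac1d\Big)^2\le\frac5d\le\frac1{(n+1)^2}.\qquad∎
$$

## 5. The Noether–Fano argument

The next lemma is classical. We include a proof to show that it holds in every characteristic.

**Lemma 9.** *Let $\rho\colon N\to M$ be a birational morphism of smooth varieties, not necessarily proper. Let $I\subset\mathcal O_M$ be an ideal whose zero set has codimension at least two, and whose order at every point is at most $\nu$. For a prime divisor $E\subset N$, let $m_E$ be the order of $I\mathcal O_N$ along $E$, and let $a_E\geq0$ be the order of the Jacobian determinant of $\rho$ along $E$. Then $m_E\le\nu a_E$.*

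*Proof.* We use strong induction on $a_E$. We may assume that $m_E>0$. Then $\Lambda=\overline{\rho(E)}$ has codimension $c\ge2$. Shrink $M$ around the generic point of $\Lambda$, so that $\Lambda$ is smooth and $I$ has the same order $m\le\nu$ at all points of $\Lambda$.

Let $M'\to M$ be the blowup of $\Lambda$, with exceptional divisor $F$. Write $I\mathcal O_{M'}=\mathcal O(-mF)\,I'$. On each fibre $\mathbb P^{c-1}$ of $F\to\Lambda$, the restriction of $I'$ contains the local equations of a hypersurface of degree $m$. This hypersurface is given by the initial form of an element of $I$ of order $m$. So $I'$ has order at most $\nu$ everywhere, and its zero set does not contain $F$. Thus $I'$ satisfies the hypotheses of the lemma.

After shrinking $N$ around the generic point of $E$, the morphism $\rho$ lifts to $M'$. Let $m'_E$ and $a'_E$ be the corresponding numbers for the lift and $I'$. Let $e\ge1$ be the order of the pullback of $F$ along $E$. Then

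$$
m_E=m'_E+me,\qquad a_E=a'_E+(c-1)e .
$$

In particular $0\le a'_E<a_E$. By induction, $m_E\le\nu a'_E+\nu e\le\nu a_E$. ∎

A function that is regular at the generic point of $C$ is regular at some closed point of $C$. So in the remaining parts of Theorem 1 we may assume that $o$ is closed.

**Proof of Theorem 1(2).** First we reduce to an algebraically closed ground field. By part (1), $k(V)$ is purely transcendental over $k$. Hence $L\otimes_k\bar k$ is a field, $\bar k(V)=(L\otimes_k\bar k)(\tau)$, and $k(V)\cap\bar k=k$. So we may assume that $k=\bar k$.

Suppose that $r\in L\cap\mathcal O_{V,o}$ is nonconstant. Write $r=P_0/P_1$ as above, and let $I\subset\mathcal O_{\mathbb P^n}$ be the ideal generated by $P_0$ and $P_1$.

The field $L$ is finitely generated over $k$. Choose a smooth affine variety $B$ with function field $L$, on which $r$ is regular. The equality $L(\tau)=k(\mathbb P^n)$ defines a birational map

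$$
\rho\colon N=B\times\mathbb P^1\dashrightarrow\mathbb P^n .
$$

Its indeterminacy locus has codimension at least two, so it does not dominate $B$. After shrinking $B$, we may assume that $\rho$ is a morphism.

Let $\Theta$ be the pullback of the hyperplane class. Since $\rho^*P_0=r\,\rho^*P_1$ and $r$ is regular on $N$, the ideal $I\mathcal O_N$ is the ideal of the divisor of $\rho^*P_1$. In the notation of Lemma 9, we therefore have

$$
D\Theta\sim\sum_Em_EE,\qquad K_N+(n+1)\Theta\sim\sum_Ea_EE .
$$

Let $\ell$ be a general fibre of $N\to B$. Then $K_N\cdot\ell=-2$, all the numbers $E\cdot\ell$ are nonnegative, and $e=\Theta\cdot\ell$ is positive. Lemma 9 gives

$$
De=\sum_Em_E(E\cdot\ell)\le\nu\sum_Ea_E(E\cdot\ell)=\nu\big((n+1)e-2\big)\le(n+1)\nu e .
$$

This contradicts Proposition 8. ∎

**Proof of Theorem 1(3).** Write $r=P_0/P_1$, and let $I$ be as above. By [Hi], there is a birational morphism $\rho\colon N\to\mathbb P^n$, with $N$ smooth and projective, such that $I\mathcal O_N$ is invertible. Let $\Theta$ again be the pullback of the hyperplane class.

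Then $r$ defines a morphism $N\to\mathbb P^1$ with fibre class $F\sim D\Theta-\sum m_EE$. Hence

$$
\nu K_N+F\sim\big(D-(n+1)\nu\big)\Theta+\sum_E(\nu a_E-m_E)E .
$$

Here $\nu\ge1$, because $P_0$ and $P_1$ have a common zero. The coefficient of $\Theta$ is positive by Proposition 8. The last sum is effective by Lemma 9.

Let $F_0$ be a component of a general fibre. It is smooth, it is not a component of the last sum, and $\rho$ maps it birationally onto its image. Also $F|_{F_0}\sim0$ and $K_N|_{F_0}\sim K_{F_0}$. Restricting to $F_0$ shows that $\nu K_{F_0}$ is the sum of a big class and an effective class. So $F_0$ is of general type. ∎

## 6. Consequences

**Proof of Corollary 2.**

(1) Suppose that a neighbourhood of $o\in C$ has a birational morphism to $B\times\mathbb A^1$. Let $b\in B$ be the image of $o$. By Theorem 1(2),

$$
\mathcal O_{B,b}\subset k(B)\cap\mathcal O_{V,o}=k .
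$$

This is impossible, since $\dim B=n-1>0$. In particular, no neighbourhood of $o$ is isomorphic to an open subset of $B\times\mathbb A^1$, or of $\mathbb A^n$.

A birational map to $\mathbb P^n$ that is defined at $o$ would map a neighbourhood of $o$ into a standard chart $\mathbb A^{n-1}\times\mathbb A^1$. So no such map exists.

(2) Take a projective closure of $V$. Resolve its singularities by a projective morphism that is an isomorphism over the smooth locus. This is possible in characteristic zero [Hi], and in dimension three over a perfect field [CP]. The result is a smooth projective rational variety $M$ that contains $V$ as an open subset. By (1), $M$ is not plain.

(3) Take $k=\mathbb C$. By the weak factorization theorem [AKMW], there is a chain of smooth projective varieties

$$
\mathbb P^n=M_0,\ M_1,\ \dots,\ M_s=M
$$

in which each step is a blowup along a smooth subvariety, or the inverse of one. Let $M_i$ be the first member that is not plain. Blowups along smooth subvarieties preserve plainness [BHSV, §4]. So the plain variety $M_{i-1}$ must be a blowup of $M_i$. ∎

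**The size of the non-plain locus.** A smooth rational complex variety is plain outside a closed subset of codimension at least two. Indeed, by Zariski's lemma [KM, Lemma 2.45], the local ring of any of its prime divisors is reached from $\mathbb P^n$ by finitely many blowups of the centres of the corresponding valuation. After shrinking, these centres are smooth, so [BHSV, §4] applies.

For $n=3$, the non-plain locus of our example therefore has the largest possible dimension. The example also shows that plainness in codimension one does not imply plainness. That implication was suggested in [BHSV, §3] as a route to the conjecture.

**Stabilization.** Over $\mathbb C$, the product $V\times\mathbb A^2$ is plain by [Ba2], while $V$ is not. So plainness does not satisfy cancellation, even among rational varieties, and the affine factor in Banecki's theorem cannot be removed altogether. This paper does not decide whether $M\times\mathbb A^1$ is plain for every smooth rational $M$.
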